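\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\sL}{\mathsf L}
\newcommand{\ii}{\mathsf i}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fd}{\mathfrak d}
\newcommand{\one}{\mathbf 1}
\newcommand{\Ent}{\operatorname{Ent}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
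\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}

\title[The Gaussian free field from the Jack--Gibbs property]{Gaussian free field fluctuations for Jack--Gibbs lozenge tilings of general domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study random lozenge tilings with the Jack--Gibbs property. This is the resampling rule of discrete $\beta$-corners processes, and for $\beta=2$ it is that of uniform tilings. For every $\beta>0$ we show that this property alone produces the Gaussian free field, whatever the domain and the boundary conditions. Specifically, conditionally on the tiling outside any smooth subdomain of the liquid region, the centered height function converges to the Dirichlet Gaussian free field of that subdomain in the Kenyon--Okounkov complex structure. This extends Kenyon's theorem on curved limit shapes to all $\beta$, and it reduces the Kenyon--Okounkov conjecture for all $\beta$ to an upper bound on a variance. The proof combines local forms of the dynamical and multi-level loop equations, and closes them with an energy estimate.
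\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main result}

\subsection{Preface}
Dimitrov and Knizel \cite{DK24} proved that the height function of the $\beta$-Krawtchouk corners process converges to a pull-back of the Gaussian free field (GFF), with $\beta$ entering only through a prefactor. Their measure has two features. It satisfies the Jack--Gibbs property of \cite{GS}, and each of its levels is an explicit discrete $\beta$-ensemble. Their proof uses both, but one expects the first to be the reason for the GFF.

In this paper we confirm that expectation. We assume the Gibbs property in an open set and nothing about the law of the tiling outside it. In particular, there is no formula for any marginal, and no explicit Markov chain generates the rows. It was suggested in \cite{DK24} that the multi-level loop equations of \cite{DK21} and the dynamical loop equations of \cite{GH} should be used together. This is what we do, although an additional estimate is needed to close the resulting system.

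\subsection{Lozenge tilings}
For uniform tilings the limit shape is given by the variational principle of \cite{CKP}. In the liquid region it solves the complex Burgers equation \cite{KO}, which defines a complex structure there. The Kenyon--Okounkov conjecture states that the fluctuations converge to the Dirichlet GFF in this structure. Kenyon \cite{K08} proved this for specially constructed domains that approximate a given liquid limit shape, see also \cite{BLR,Las}. Domains with frozen regions were treated in \cite{Pet,BuG,BGG26}, and recently Huang \cite{H26} treated simply connected polygons with a connected liquid region.

For general $\beta$ there is no Kasteleyn matrix and no spanning tree. Gaussian fluctuations are known for discrete $\beta$-ensembles \cite{BGG,BGG26}, for the Jacobi and Krawtchouk corners processes \cite{BG,DK24}, for models accessible through Jack generating functions or explicit transition probabilities \cite{HJ,GH}, and for the Airy$_\beta$ line ensemble \cite{GZ}. For arbitrary top and bottom rows, Guionnet and Huang \cite{GuH} proved a large deviation principle. We know of no fluctuation result for $\beta\ne2$ with general boundary conditions.

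Among other non-determinantal models, the GFF has been obtained for uniformly convex gradient fields \cite{NS,Mil}, for weakly interacting dimers with a constant slope \cite{GMT}, and for the six-vertex model \cite{ADHLM}.

\subsection{General model}
Fix $\theta>0$. A \emph{path family} $\mathbf x$ consists of positions $x_i(t)\in\Z-i\theta$, for $1\le i\le n$ and $0\le t\le\mathsf T$, such that $x_i(t)-x_{i+1}(t)\ge\theta$ and $x_i(t+1)-x_i(t)\in\{0,1\}$. Let $I_t$ be the set of particles that jump at time $t$, and put
\begin{equation}\label{W}
W(\mathbf x)=\prod_{t}\ \prod_{i\in I_t,\ j\notin I_t}\Big(1+\frac{\theta}{x_i(t)-x_j(t)}\Big).
\end{equation}
The integers $x_i(t)+(\theta-1)i$ form the non-intersecting paths of a lozenge tiling. Suppose that $\lambda_i(t)=x_i(t)+i\theta\ge0$. Up to a factor depending on the first and last rows, $W$ is then the product of the skew Jack polynomials $J_{\lambda(t+1)'/\lambda(t)'}(1;\theta^{-1})$, see \cite[Section 1.1]{GuH}. Thus the paths repel with $\beta=2\theta$, and the remaining lozenges interlace as in a discrete corners process with $\beta=2/\theta$.

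Let $N$ be a large parameter, with $n,\mathsf T\le CN$. The \emph{height function} is
$$H_N(x,t)=\#\{i: x_i(\lfloor Nt\rfloor)>Nx\}.$$
For an open set $B$ we write $\cF_B$ for the $\sigma$-algebra generated by $H_N$ outside $B$.

\begin{definition}
A probability measure $\PP_N$ on path families is \emph{Jack--Gibbs in} $B\Subset\R\times(0,\mathsf T/N)$ if $\PP_N(\mathbf x)/W(\mathbf x)$ depends only on the restriction of $H_N$ to the complement of $B$.
\end{definition}

\begin{assumption}\label{As}
The set $U\subset\R^2$ is open, and for each $B\Subset U$ the measure $\PP_N$ is Jack--Gibbs in $B$ for large $N$. The functions $H_N/N$ converge in probability, locally uniformly on $U$, to a deterministic function $h$.
\end{assumption}

This covers the processes in \cite{DK24} and the bridges in \cite{GuH}. By Proposition \ref{LLN}, it also covers the Jack-weighted tilings of any Lipschitz domain with converging boundary values.

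For a function $h$ put $\rho=-\partial_xh$ and $\rho_1=\partial_th$. These are the densities of all particles and of jumping particles. The gradient is \emph{liquid} if $0<\rho_1<\rho<1/\theta$. In that case the \emph{complex slope} $f$, with $\Im f>0$, is defined by
$$\arg f=\pi\theta\rho,\qquad \arg(1+f)=\pi\theta\rho_1 .$$
A \emph{solution} is a smooth function with liquid gradient that satisfies the complex Burgers equation
\begin{equation}\label{Burgers}
Df=0,\qquad\text{where } D=(1+f)\partial_t+f\partial_x .
\end{equation}
To a solution we attach the Dirichlet form and the elliptic operator
\begin{equation}\label{form}
\cE(u,v)=\iint\frac{\Re\big(Du\cdot\overline{Dv}\big)}{\Im f}\,dx\,dt=\langle\sL u,v\rangle .
\end{equation}
In a local coordinate annihilated by $D$, the form $\cE$ is the usual Dirichlet integral. Hence the Dirichlet inverse $\sL_B^{-1}$ is the covariance of the GFF on $B$ in the Kenyon--Okounkov complex structure. A direct computation shows that the linearization of $\partial_t\log|f|+\partial_x\log|1+f|$ with respect to $h$ is $-\pi\theta\sL$.

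\subsection{Main results and methods}
The \emph{liquid region} $\cD$ is the set of points of $U$ at which $h$ is differentiable with a liquid gradient.

\begin{theorem}\label{ThmReg}
Under Assumption \ref{As} the set $\cD$ is open, and $h$ is a solution on $\cD$.
\end{theorem}

Our main result is the following.

\begin{theorem}\label{ThmMain}
Fix $\theta>0$ and suppose that Assumption \ref{As} holds. Let $B\Subset\cD$ be open with smooth boundary, and let $\varphi_1,\dots,\varphi_m\in C_c^\infty(B)$. Then the conditional joint moments, given $\cF_B$, of
$$\sqrt{\pi\theta}\,\big\langle H_N-\E[H_N\mid\cF_B],\varphi_i\big\rangle,\qquad i=1,\dots,m,$$
converge in probability to those of the centered Gaussian vector with covariance $\langle\varphi_i,\sL_B^{-1}\varphi_j\rangle$.

Moreover, there are $\cF_B$-measurable solutions $h_N$ on $B$ such that, in probability, $h_N\to h$ in every $C^k$ and $N^{-\varepsilon}\langle H_N-Nh_N,\varphi_i\rangle\to0$ for every $\varepsilon>0$.
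\end{theorem}

\begin{corollary}\label{Cor}
Suppose that Assumption \ref{As} holds.

{\rm(a)} For every $B$ as above there are deterministic configurations outside $B$ for which the Jack-weighted tilings of $B$ have limit shape $h$, and $\sqrt{\pi\theta}(H_N-\E H_N)$ converges in the sense of moments to the Dirichlet GFF on $B$.

{\rm(b)} For $\varphi\in C_c^\infty(\cD)$ put $X_N=\sqrt{\pi\theta}\langle H_N-\E H_N,\varphi\rangle$. Let $V=\sup_{B\Subset\cD}\langle\varphi,\sL_B^{-1}\varphi\rangle$ be the variance predicted by Kenyon and Okounkov. Then $\liminf\E X_N^2\ge V$. If $\limsup\E X_N^2\le V<\infty$, then $X_N$ converges in law to a centered Gaussian of variance $V$.
\end{corollary}

\begin{remark}
Part (a) is the analogue for all $\beta$ of the theorems in \cite{K08,Las}, and it holds for typical boundary values rather than specially constructed ones. We do not prove the upper bound in part (b), which concerns the behavior near $\partial\cD$. In particular, we do not prove the unconditioned Kenyon--Okounkov conjecture for a prescribed polygon. Some conditioning is necessary under Assumption \ref{As}, since the boundary values may be random.
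\end{remark}

We now describe the proof. The aim is the Gaussian integration by parts formula in Proposition \ref{Ward}. Advancing one jump of one particle gives two exact identities. The first is the pole cancellation behind the dynamical loop equation \cite{GH}. The second is a conservation law, which is a path version of the multi-level loop equation \cite{DK21}. Both involve a number $r_t(i)$, which is essentially the ratio of the partition functions of the future after and before particle $i$ is moved by one site. For the Markov chains in \cite{GH} this ratio is a known smooth function of $x_i(t)$. For us it is unknown. The two identities average it with different microscopic weights, so they do not close.

Our main observation is that $r$ solves a backward equation for a random walk on the particles, with explicit inverse-square rates and an explicit invariant measure (Lemma \ref{Eqn}). An energy estimate then shows that $r$ has almost no microscopic oscillation, and this closes the system. The idea is related to the Helffer--Sj\"ostrand representation \cite{NS}, to the parabolic equation of \cite{EY}, and to the monotone coupling in \cite{HP}. It needs a priori control of the tiling at all mesoscopic scales. We obtain this from a variational principle with a polynomial error, followed by an iteration over scales in the spirit of \cite{AL,AS}.

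\subsection{Paper outline}
Section \ref{S2} proves the quantitative variational principle. Section \ref{S3} derives the mesoscopic estimates and Theorem \ref{ThmReg}. Section \ref{S4} establishes the integration by parts formula, and Section \ref{S5} deduces Theorem \ref{ThmMain} and Corollary \ref{Cor}. The positive constants $c$ and $C$ may change from line to line.

\section{A quantitative variational principle}\label{S2}
In Section \ref{S21} we rewrite the weight so that its interaction is summable. In Section \ref{S22} we compute the free energy of a box with a polynomial error. In Section \ref{S23} we glue boxes together, following the scheme of \cite{CKP}.

\subsection{Lattice coordinates}\label{S21}
Let $\hat H(y,t)=\#\{i:x_i(t)+(\theta-1)i\ge y\}$ be the usual height function of the tiling. We keep the paths constant outside $[0,\mathsf T]$, and extend $\hat H$ linearly to the lattice triangles, whose sides have directions $(1,0),(0,1),(1,1)$. The shear $(y,t,\hat H)\mapsto(y-(\theta-1)\hat H,t,\hat H)$ maps its graph to within $O(1)$ of the graph of the unscaled function $H$.

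We identify a gradient $\nabla g$ with the proportions of resting, jumping and empty sites,
$$s=(s_0,s_1,s_2)=(-\partial_yg-\partial_tg,\ \partial_tg,\ 1+\partial_yg).$$
A Lipschitz function on the plane is \emph{admissible} if all $s_k\ge0$, and \emph{$\mu$-liquid} if all $s_k\ge\mu$. We use the standard extension criterion. A function on a set extends admissibly if and only if $g(z)-g(z')\le\|z-z'\|$ for all pairs, where $\|\cdot\|$ is the support function of the triangle of slopes. Integer data at lattice points then extend to a tiling. A $\mu$-liquid function satisfies these inequalities with slack $c\mu|z-z'|$.

Let $\Lambda(u)=-\int_0^u\log(2\sin v)\,dv$. For $s\in[0,\infty)^3$ put $a=\theta s_0+\theta s_1+s_2$ and
$$\sigma(s)=\frac a{\pi\theta}\Big[\Lambda\Big(\frac{\pi\theta s_0}a\Big)+\Lambda\Big(\frac{\pi\theta s_1}a\Big)+\Lambda\Big(\frac{\pi s_2}a\Big)\Big].$$
This is the homogeneous extension of the lozenge entropy, composed with a linear map. It is therefore concave, non-negative and H\"older continuous, and it vanishes if some $s_k=0$. On the simplex its Hessian is at most $-c\min_ks_k$. By homogeneity, the shear turns $\iint\sigma(\nabla g)$ into $\iint\sigma(\rho-\rho_1,\rho_1,1-\theta\rho)$. The derivatives of the last integrand in $\rho$ and $\rho_1$ are $\log|1+f|$ and $-\log|f|$, so its Euler--Lagrange equation is \eqref{Burgers}. We use the word ``solution'' in both coordinate systems.

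For an odd function $\mathsf e$ put $\tau_{\mathsf e}(d)=\mathsf e(d+\theta)/\mathsf e(d)$ and $S_{\mathsf e}(d)=\tau_{\mathsf e}(d)\tau_{\mathsf e}(-d-1)$. In the weight $\prod_t\prod_{i\in I_t,j\notin I_t}\tau_{\mathsf e}(x_i-x_j)$, a pair contributes $\tau_{\mathsf e}(d)$ when its distance grows from $d$ to $d+1$, and $\tau_{\mathsf e}(-d-1)$ for the reverse move. These two factors can be written as
\begin{equation}\label{gauge}
S_{\mathsf e}(d)^{1/2}\,e^{\pm(\Psi(d+1)-\Psi(d))},\qquad \Psi(d)=\theta\log\mathsf e(d)+O(1/d).
\end{equation}
By Taylor's formula this holds for $\mathsf e(d)=d$, and for $\mathsf e(d)=\tanh\kappa d$ uniformly in $\kappa\le1$. It also holds for $\mathsf e(d)=2\sin(\pi d/L)$, with error $O(1/\min(d,L-d))$.

The factors with $\Psi$ telescope in time. In the Gibbs property we may therefore replace $W$ by
$$\hat W=\prod_t\prod_{i\in I_t,\,j\notin I_t}S(x_i-x_j)^{1/2},\qquad S(d)=1+\frac{\theta(1-\theta)}{d(d+1)} .$$
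For the values that occur, $|\log S(d)|\le C/d^2$. Hence the factors involving $A$ given sites contribute $e^{O(A)}$, and those linking an $\ell\times\ell$ box to its complement contribute $e^{O(\ell\log\ell)}$. For a box with given boundary values, let $Z_\square$ be the sum of $\hat W$ over its tilings, counting only pairs inside the box. Let $s_\square$ be the mean slope, which is determined by the boundary values.

\subsection{The free energy of a box}\label{S22}
We start with a single row. Put $\gamma=1/100$, $\eta=\ell^{-\gamma}$, $b=\ell^{1-\gamma}$, $\kappa=\pi/(4b)$ and $\tau=\tau_{\tanh(\kappa\,\cdot)}$. Define
$$\mathcal H_\lambda(\rho)=\max_{0\le\rho_1\le\rho}\big[\sigma(\rho-\rho_1,\rho_1,1-\theta\rho)+\lambda\rho_1\big].$$
The maximizer is $\partial_\lambda\mathcal H_\lambda(\rho)=(\pi\theta)^{-1}\arg(1+e^{\lambda+\ii\pi\theta\rho})$.

\begin{lemma}\label{row}
Let $u_1>\dots>u_m$ lie in an interval of length $C\ell$ and have gaps at least $\theta+\eta$. Put
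$$Z(\lambda)=\sum_Ie^{\lambda|I|}\prod_{i\in I,\,j\notin I}\tau(u_i-u_j),\qquad \bar\rho(x)=\frac1{\pi\theta}\sum_i\int_0^\theta\frac{2\kappa\,dv}{\cosh2\kappa(x-u_i+v)} .$$
Then $\log Z(\lambda)\le\int\mathcal H_\lambda(\bar\rho(x))\,dx+O(\ell^{5/6})$ for $|\lambda|\le\gamma\log\ell$.
\end{lemma}

\begin{proof}
Let $\lambda\le\gamma\log\ell$, and sample $I$ according to the terms of $Z(\lambda)$. Put $p(z)=\prod_{i\in I}\tau(z-u_i)$, $q(z)=\prod_{j\notin I}\tau(z-u_j)$ and $F(z)=e^\lambda q(z)+1/p(z-\theta)$. In the strip $|\Im z|\le b$ the only poles of $F$ are the $u_j$. Their residues $\nu_j$ satisfy
$$\PP(I)\nu_j(I)=-\PP(I\cup j)\nu_j(I\cup j)>0\qquad(j\notin I).$$
Let $g(z)=\sum_j\nu_j\kappa/\sinh\kappa(z-u_j)$, so that $F-g$ is analytic in the strip.

For $b/2\le|\Im z|\le b$ the logarithms of $p$ and $q$ are bounded, and they change by $O(1/b)$ when one element is added to $I$. We integrate along $|\Im z|=b/2$. This shows that $\sum_{j\notin I}\nu_j\le Ce^\lambda\ell$, and that on the line $\Im z=-b$ adding an element changes $g$ by $O((1+e^\lambda)/b)$. On that line
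$$\E|g(z)|^2=\E\sum_{j\notin I}\frac{\kappa\nu_j}{\sinh\kappa(z-u_j)}\,\overline{\big(g(z;I)-g(z;I\cup j)\big)}\le C\ell^{-1+4\gamma}.$$
The same bound holds for $bg'$. Away from the particles, $g$ and $F-1-e^\lambda$ decay exponentially on the scale $b$. Hence, with probability $1-O(\ell^{-1/5})$, we have $|g|\le\ell^{-1/4}$ on the whole line.

By the choice of $\kappa$, for $z=x-\ii b$ we have $|p|=|q|=1$, $pq=e^{\ii\pi\theta\bar\rho(x)}$ and $\int\arg p\,dx=\pi\theta|I|$. The condition on the gaps gives $\theta\bar\rho\le1-c\eta$, so $|1+e^\lambda pq|\ge c\eta$. On the above event, therefore,
$$F-g=\frac{1+e^{\lambda+\ii\pi\theta\bar\rho}}{p}\,\big(1+O(\ell^{-1/5})\big).$$
The argument of the right side returns to zero at both ends of the line. Since $F-g$ is real on $\R$, the argument principle shows that it has no zeros in the strip. Cauchy's theorem for $\log[(F-g)/(1+e^\lambda)]$ now gives $\int\arg(F-g)(x-\ii b)\,dx=0$. Consequently
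$$\partial_\lambda\log Z=\E|I|=\int\partial_\lambda\mathcal H_\lambda(\bar\rho)\,dx+O(\ell^{4/5}).$$
Finally, $Z(\lambda)\le(1+e^\lambda\ell^{C})^m\le2$ at $\lambda=-C'\log\ell$. We integrate from this value.
\end{proof}

\begin{lemma}\label{upper}
For large $\ell$ and all boundary values, $\log Z_\square\le\ell^2\sigma(s_\square)+\ell^{2-c}$.
\end{lemma}

\begin{proof}
Replace $x_i$ by $u_i=x_i-\eta i$, and $S$ by $S_{\tanh(\kappa\,\cdot)}$. The logarithms of these two functions differ by $O(\min(b^{-2},d^{-2}))$, so the logarithm of the weight of a row changes by $O(\eta\ell+\ell/b)$. Each pair of particles is in the box during an interval of time, and at most $2\ell$ particles visit the box. By \eqref{gauge}, passing to the factors $\tau$ therefore costs $e^{O(\ell b\log\ell)}$.

Write $s=s_\square$. The boundary values fix the total number $s_1\ell^2$ of jumps and the number $m_t$ of particles in row $t$. We insert the factors $e^{\lambda|I_t|}$ and sum over the rows one at a time using Lemma \ref{row}. In row $t$ the function $\bar\rho$ has mass $m_t$, and it is negligible outside an interval of length $\theta m_t+\ell-m_t+O(\eta\ell\log^2\ell)$. Concavity, homogeneity and H\"older continuity of $\sigma$ give
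$$\ell^{-2}\log Z_\square\le\max_{0\le a\le s_0+s_1}\big[\sigma(s_0+s_1-a,a,s_2+\eta)+\lambda(a-s_1)\big]+\ell^{-c}.$$
If some $|\lambda|\le\gamma\log\ell$ makes $a=s_1$ the maximizer, we are done. Otherwise we take the appropriate endpoint. The maximizer then satisfies either $s_1\le a\le C\eta$ with $\lambda<0$, or $s_0\le s_0+s_1-a\le C\eta$ with $\lambda>0$. In both cases the maximum is at most $\ell^{-c}$.
\end{proof}

\begin{lemma}\label{lower}
There are $c,c_1>0$ such that the following holds for large $\ell$. If $\min s_k\ge\ell^{-c_1}$, then there are boundary values within $\ell^{1-c}$ of an affine function of slope $s$ for which $\log Z_\square\ge\ell^2\sigma(s)-\ell^{2-c}$.
\end{lemma}

\begin{proof}
Consider tilings with horizontal period $\ell$ that have $m=\lfloor(s_0+s_1)\ell\rfloor$ particles per period and $k=\lfloor s_1\ell\rfloor$ jumps in each of $\ell$ rows. The $x_i$ then live on a circle of length $L=\ell+(\theta-1)m$. Take $\mathsf e(d)=2\sin(\pi d/L)$. The weight of a step is non-negative, and it vanishes exactly when paths collide. Applying the $k$-th Macdonald operator to the constant function \cite[Chapter VI.3--4]{Mac} gives
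$$\sum_{|I|=k}\prod_{i\in I,\,j\notin I}\tau_{\mathsf e}(x_i-x_j)=\prod_{r=1}^k\frac{\sin(\pi\theta(m-r+1)/L)}{\sin(\pi\theta r/L)}=e^{\ell\sigma(s)+O(\log\ell)} .$$
Start from particles that are equally spaced up to $O(1)$. By Hadamard's inequality they maximize $\sum_{i<j}\Psi(x_i-x_j)$ up to $O(\ell\log\ell)$. Replacing $S_{\mathsf e}$ by $S$ within one period costs $O(\log\ell)$ per row. By \eqref{gauge}, these tilings of the box have total weight at least $\exp(\ell^2\sigma(s)-C\ell\log\ell)$.

Now cut the box into boxes of side $\lfloor\sqrt\ell\rfloor$, and apply Lemma \ref{upper} to each of them. The average of their slopes is $s+O(\ell^{-1/2})$, and $|\nabla\sigma(s)|=O(\log\ell)$. Moreover,
$$\sigma(s')\le\sigma(s)+\nabla\sigma(s)(s'-s)-c\ell^{-c_1}|s'-s|^2.$$
If $c_1$ and $c_2$ are small, it follows that half of the weight comes from tilings for which the average of $|s'-s|^2$ over the small boxes is at most $\ell^{-c_2}$. By the Poincar\'e inequality and the Lipschitz bound, such tilings are within $\ell^{1-c}$ of a plane of slope $s$. There are $e^{O(\ell)}$ possible boundary values, so one of them has the required weight.
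\end{proof}

\subsection{Almost maximizers}\label{S23}
Let $V$ be a bounded Lipschitz open set. Fix a tiling with rescaled height function $h_0=R^{-1}\hat H(R\,\cdot)$. Resample it in $RV$ with the weight $\hat W$, and call the new rescaled height function $\hat h_R$. Let $\pi_0$ be an affine function of slope $(\frac13,\frac13,\frac13)$ that agrees with $h_0$ at a point of $V$. Let $\mathcal A_\varepsilon$ be the set of admissible functions equal to $h_0^\varepsilon=(1-\varepsilon)h_0+\varepsilon\pi_0$ outside $V$. Let $g_*$ maximize $\Ent(g)=\iint_V\sigma(\nabla g)$ over $\mathcal A_\varepsilon$.

\begin{proposition}\label{almost}
There is $c>0$ such that the following holds for $R^{-c}\le\varepsilon\le1/2$ and large $R$. With probability at least $1-e^{-R}$, some $g\in\mathcal A_\varepsilon$ satisfies $|g-\hat h_R|\le C\varepsilon$ on $V$ and $\Ent(g)\ge\Ent(g_*)-C\varepsilon$.
\end{proposition}

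\begin{proof}
Put $\mu=\varepsilon^5$ and $\ell=\lfloor\sqrt R\rfloor$. Mollify $g_*$ at scale $\mu$, multiply the result by $1-\mu$, and add $\mu\pi_0$. This gives a $\mu/3$-liquid function $v$ with $|v-g_*|\le C\mu$ near $V$, $|\nabla^2v|\le C/\mu$ and $\Ent(v)\ge\Ent(g_*)-C\mu$. Below $c'$ denotes constants that do not depend on $c$, and $c$ is taken small compared with them.

\step1 Let $a\in R^{-1}\Z$ be bounded. Let $O\subset RV$ be a union of boxes of a translate of the $\ell$-grid. Suppose that the $\ell R^{1/10}$-neighborhood of $\partial O$ has area at most $R^{2-1/5}$. Condition on the tiling outside $O$, and suppose that $|\hat h_R-v-a|\le C\ell/R$ on $\partial O/R$. We claim that
\begin{equation}\label{claimO}
\sum_{\square\subset O}\ell^2\sigma(s_\square)\ge R^2\iint_{O/R}\sigma(\nabla v)-R^{2-c'}
\end{equation}
except with probability $\exp(-R^{2-c'}/2)$.

To bound the partition function from below, discard the boxes within $\ell R^{1/10}/2$ of $\partial O$. Shrink each remaining box by a margin $C\ell^{1-c'}/\mu$. Give it the boundary values of Lemma \ref{lower}, with the slope and height of $R(v+a)$ at its center. By the extension criterion, these values and those on $\partial O$ belong to a common tiling. The logarithm of the partition function is thus at least $R^2\iint_{O/R}\sigma(\nabla v)-R^{2-c'}$.

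On the other hand, there are $e^{O(R^2/\ell)}$ choices for the heights on the grid lines. For each of them Lemma \ref{upper} bounds the weight by $\exp(\sum\ell^2\sigma(s_\square)+R^{2-c'})$. This proves the claim, with a smaller $c'$. There are $e^{O(R)}$ pairs $(O,a)$. So with probability $1-e^{-R}$, the bound \eqref{claimO} holds for all pairs that satisfy the hypotheses.

\step2 Let $\bar h$ be the moving average of $\hat h_R$ over squares of side $\ell/R$. On $\partial V$ we have $|\bar h-v|\le C_1\varepsilon$. By the pigeonhole principle there is $a\in[2C_1\varepsilon,3C_1\varepsilon]\cap R^{-1}\Z$ such that $V\cap\{|\bar h-v-a|\le R^{-1/4}\}$ has area at most $R^{-1/5}$. Put $V_a=V\cap\{\bar h>v+a\}$, and let $O$ consist of the grid boxes with centers in $RV_a$. The pair $(O,a)$ satisfies the hypotheses of Step 1. Averaging \eqref{claimO} over the translates of the grid gives
$$\iint_{V_a}\big(\sigma(\nabla\bar h)-\sigma(\nabla v)\big)\ge-R^{-c'} .$$
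The same holds on $V\cap\{\bar h<v-a'\}$ for a suitable $a'$.

Let $g_1$ be the median of $\bar h-a$, $v$ and $\bar h+a'$. It is admissible, it equals $v$ on $\partial V$, and it is within $C\varepsilon$ of $\hat h_R$. Also $\Ent(g_1)\ge\Ent(g_*)-C\mu$. The function $(1-\varepsilon^2)g_1+\varepsilon^2h_0^\varepsilon$ is $\varepsilon^3/3$-liquid and within $C\mu$ of $h^\varepsilon_0$ on $\partial V$. By the extension criterion, we can modify it within distance $C\mu/\varepsilon^3=C\varepsilon^2$ of $V^c$ to obtain the required $g\in\mathcal A_\varepsilon$.
\end{proof}

\begin{proposition}\label{LLN}
Suppose that $h_0$ converges uniformly on $\overline V$ as $R\to\infty$. Then $\hat h_R$ converges in probability to the maximizer of $\Ent$ with the limiting boundary values.
\end{proposition}

\begin{proof}
The maximizer $\hat h$ is unique by \cite[Proposition 4.5]{DS}. For fixed $\varepsilon$, we can modify $(1-\varepsilon)\hat h+\varepsilon\pi_0$ within distance $o(1)$ of $V^c$ so that it lies in $\mathcal A_\varepsilon$. Thus $\Ent(g_*)\ge\Ent(\hat h)-C\varepsilon-o(1)$. The statement follows from Proposition \ref{almost}, compactness, and upper semicontinuity of $\Ent$.
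\end{proof}

We next use Savin's theorem \cite[Theorem 1.1]{Sav} in the following form. Let $A(p)$ be smooth and positive definite near $p=0$. Let $g$ solve $\operatorname{tr}(A(\nabla g)\nabla^2g)=0$ in the unit disc in the viscosity sense, for test functions with small gradient. If $\|g\|_\infty$ is small enough, then $g$ is small in $C^{2,\alpha}$ on the disc of radius $1/2$.

\begin{lemma}\label{local}
Let $\hat h$ be a solution near $\overline V$, and let $V'\Subset V$ be smooth. Suppose that $|h_0-\hat h|\le\delta$ on $\partial V$, with $\delta$ small and $R$ large. Then there is a deterministic solution $g_*$ on $V'$ such that $\|g_*-\hat h\|_{C^k}\le C_k(\delta+R^{-c})$ for all $k$. With probability at least $1-e^{-R}$, the oscillation of $\hat h_R-g_*$ on each component of $V'$ is at most $R^{-c}$. The constants are uniform over affine $\hat h$ with slopes in a compact set of liquid slopes.
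\end{lemma}

\begin{proof}
Take $\varepsilon$ to be a small negative power of $R$. The function $\sigma$ is strictly concave at liquid slopes. If $g_*$ exceeded $\hat h+\delta+C\varepsilon$ somewhere, the minimum of the two functions would have larger entropy than $g_*$. The same argument applies from below, so $|g_*-\hat h|\le\delta+C\varepsilon$.

Truncating by test functions in the same way shows that $g_*$ is a viscosity solution for test functions with liquid gradient. By Savin's theorem on small discs and Schauder estimates, $g_*$ is a solution with bounded derivatives near $\overline{V'}$. The difference $g_*-\hat h$ solves a linear elliptic equation, which gives the $C^k$ bounds.

Let $g$ be as in Proposition \ref{almost}. Since $\Ent((g+g_*)/2)\le\Ent(g_*)$, we have $\iint_{V'}|\nabla g-\nabla g_*|^2\le C\varepsilon$. The Poincar\'e inequality and the Lipschitz bound give the estimate on the oscillation.
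\end{proof}

\section{Mesoscopic estimates}\label{S3}
In this section we prove Theorem \ref{ThmReg} and the a priori bounds used in Section \ref{S4}.

We write $X\prec Y$, or $X=O_\prec(Y)$, if $\PP(|X|>N^\varepsilon Y)\le N^{-K}$ for all $\varepsilon,K>0$ and large $N$. For a random distribution, $|X|$ stands for the supremum of $|\langle X,\varphi\rangle|$ over $\|\varphi\|_{C^k}\le1$ with support in a given compact set. The index $k$ may depend on $\varepsilon$, $K$ and the set. We realize all $\PP_N$ on one probability space. By Markov's inequality and the Borel--Cantelli lemma, a bound $X\prec Y$ holds almost surely for the conditional measures given any sequence of $\sigma$-algebras.

\begin{definition}\label{regular}
Let $\PP_N$ be Jack--Gibbs in $B$. Let $h_N$ be deterministic solutions on $B$ that are, on compact sets, uniformly liquid and bounded in every $C^k$. Put $w=H_N-Nh_N$. The sequence is \emph{regular with exponent $c_0\in(0,1/2)$} if the following hold uniformly on compact subsets of $B$.
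\begin{itemize}
\item[(R1)] $w(z)\prec N^{1-c_0}$ and $w(z)-w(z')\prec1+(N|z-z'|)^{1-c_0}$.
\item[(R2)] $\#\{i\in I_t:x_i(t)/N\in[x,x']\}-N\int_x^{x'}\rho_1(y,t/N)\,dy\prec1+(N|x-x'|)^{1-c_0}$.
\item[(R3)] The measures $N^{-1}\sum_i\delta_{x_i(t)/N}$ and $N^{-1}\sum_{i\in I_t}\delta_{x_i(t)/N}$ on $\R$ are within $O_\prec(N^{-c_0})$ of deterministic measures, in the bounded Lipschitz distance.
\end{itemize}
\end{definition}

\begin{proposition}\label{PropReg}
Under Assumption \ref{As}, Theorem \ref{ThmReg} holds. Moreover, let $B_0\Subset\cD$ be open. Every subsequence has a further subsequence along which the measures $\PP_N(\cdot\mid\cF_{B_0})$ are almost surely regular on $B_0$. The exponent $c_0$ is deterministic, and the solutions $h_N$ are $\cF_{B_0}$-measurable and converge to $h$ in every $C^k$.
\end{proposition}

\begin{proof}
The proof has four steps.

\step1 Take a point of $\cD$ and pass to lattice coordinates. On a small disc of radius $r$ around it, the limit shape is within $\delta r$ of a liquid plane. We condition on the exterior of the disc and apply Lemma \ref{local} with $R=rN$. It follows that the limit shape is a solution on the disc of radius $r/2$. This proves Theorem \ref{ThmReg}.

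Next choose smooth sets $V'\Subset V$ that are compactly contained in the sheared liquid region, with $V'$ containing the image of $\overline{B_0}$. Pass to a subsequence along which $H_N/N\to h$ almost surely. Condition on the exterior of $NV$, and let $g_*$ be given by Lemma \ref{local}. On each component of $V'$, add a constant to $g_*$ so that it matches the height at one point away from the image of $\overline{B_0}$. We let $h_N$ be the sheared function. This gives the first bound in (R1) on a neighborhood of $\overline{B_0}$.

\step2 Suppose that on a disc of radius $R\ge N^\varepsilon$ the function $\hat H$ is within $\delta R$ of a liquid plane. Condition on the exterior of the disc and apply Lemma \ref{local}. With probability $1-e^{-R}$, on the concentric disc of radius $\alpha R$ the function $\hat H$ is within $\delta'\alpha R$ of a new plane, where
$$\delta'\le C\alpha\delta+C\alpha^{-1}R^{-c}.$$
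The slope changes by at most $C(\delta+R^{-c})$. Fix $\alpha$ with $C\alpha\le1/2$. We iterate this, starting from $R=N^{1-c/2}$, $\delta=CN^{-c/2}$ and a tangent plane of $g_*$. The total change of slope down to scale $R$ is $O(N^{-c/2}+R^{-c})$, so the planes stay uniformly liquid. A union bound over centers and scales gives the second bound in (R1).

Call consecutive particles \emph{packed} if their distance is $\theta$. The gradient of $h_N$ is uniformly liquid. So (R1) implies that packed clusters have size $\prec1$, and that runs of consecutive jumps of one particle have length $\prec1$.

\step3 Take the particles in a segment of microscopic length $R$, enlarged so that it cuts no packed cluster. We show that their numbers of jumps at times $t$ and $t+1$ differ by $O_\prec(R^{1-c})$.

Condition on everything except their positions $y_i=x_i(t+1)$. Let $\mathcal S$ be the set of those that jump exactly once in the two steps, and let $A\subset\mathcal S$ be the set of those that jump first. Up to a factor $R^{O(1)}$, coming from particles outside the segment, the law of $A$ on the allowed sets is
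$$P(A)\propto\prod_{i\in A,\ j\in\mathcal S\setminus A}S(x_i(t)-x_j(t)).$$
It therefore suffices to work with $P$. Consider
$$\prod_{k\in\mathcal S\setminus A}\Big(1+\frac\theta{z-y_k}\Big)\prod_{i\in A}\Big(1+\frac\theta{z-y_i}\Big)^{-1}.$$
Denote its residue at $y_j$, for $j\notin A$, by $\theta U_j$. Denote its residue at $y_j-\theta$, for $j\in A$, by $-\theta U^*_j$. These numbers are non-negative, and inspection gives $P(A)U_j(A)=P(A\cup j)U^*_j(A\cup j)$. The expansion at infinity gives $\sum U^*_j-\sum U_j=Y$, where $Y=|A|-|\mathcal S\setminus A|$. Hence
\begin{equation}\label{ladder}
\E[Y^{2k}]=\E\Big[\sum\nolimits_jU_j\cdot\big((Y+2)^{2k-1}-Y^{2k-1}\big)\Big].
\end{equation}
The residues of the first product are non-negative and sum to $\theta|\mathcal S\setminus A|$. At $z=y_j$ the second product is at most $C\exp\sum_{i<j}\theta/(x_i(t)-x_j(t))$, where the sum is over the segment. This is $\prec R^{1-c}$, by (R1) and $\theta\rho\le1-c$. So $\sum U_j\prec R^{2-c}$, and the bound depends only on the conditioning. Now \eqref{ladder} gives $Y\prec R^{1-c/2}$.

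\step4 By Step 3, the number of jumps in the segment at time $t$ differs by $O_\prec(R^{1-c})$ from its average over $T=\lceil R^{c'}\rceil$ rows, for a small $c'$. This average is $T^{-1}\sum_i(x_i(t+T)-x_i(t))$. By (R1) each displacement equals $T\rho_1/\rho+O_\prec(T^{1-c})$. Summing over $i$ and using (R1) again gives (R2) near $\overline{B_0}$.

Finally we condition on $\cF_{B_0}$. Then $h_N$ and the particles outside $B_0$ become deterministic, and (R3) follows from (R1) and (R2).
\end{proof}

\section{Loop equations}\label{S4}
The purpose of this section is to prove Proposition \ref{Ward}. Section \ref{S42} derives the exact identities and Section \ref{S43} linearizes them. Section \ref{S44} contains the energy estimate, and Section \ref{S45} completes the proof.

\subsection{Statement and conventions}
We fix a regular sequence on $B$. In this section $f,\rho,\rho_1$ and $\cE$ refer to $h_N$. We assume that
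\begin{equation}\label{apriori}
w\prec M\quad\text{as a distribution on }B,
\end{equation}
where $M$ is a power of $N$ in $[1,N^{1-c_0}]$. A \emph{tilt} is a random variable $\Gamma(X)$ of the following kind. The variable is $X=\langle w,\varphi_0\rangle+a$, where $|a|\le N^C$ and $\varphi_0$ has support in a fixed compact subset of $B$, with $\|\varphi_0\|_{C^1}\le C$. The function satisfies $1\le\Gamma(x)\le C(1+|x|)^C$ and $|\Gamma'|+|\Gamma''|\le C\Gamma$. All estimates are uniform over tilts with a given $C$.

\begin{proposition}\label{Ward}
There are $c>0$, depending only on $c_0$, and a deterministic distribution $\mathfrak m\prec1$, independent of the tilt, with the following property. For $u$ supported in a given compact subset of $B$, and for some $k$,
$$\E\big[\Gamma(X)\big(\pi\theta\,\cE(u,w)-\mathfrak m(u)\big)\big]=\langle u,\varphi_0\rangle\,\E\Gamma'(X)+O\big(MN^{-c}\|u\|_{C^k}\big)\,\E\Gamma(X).$$
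\end{proposition}

Until Section \ref{S45} we work under the probability measure proportional to $\Gamma(X)\PP_N$, and we do not use the bound on $\Gamma''$. The density is polynomially bounded, so all $\prec$ bounds persist. From now on $t$ is an integer, and smooth functions are evaluated at time $t/N$. We write $\E_t$ for the conditional expectation given the paths up to time $t$. We abbreviate $I=I_t$, $x_i=x_i(t)$ and $\hat x_i=x_i/N$. All variables below are polynomially bounded, so $\prec$ bounds pass through $\E_t$. We omit errors of size $O_\prec(N^{-10})$.

\emph{Contour integrals.} For a smooth function put $\tilde\varphi(x+\ii y)=\sum_{r\le k}\varphi^{(r)}(x)(\ii y)^r/r!$. Let $z=x-\ii\eta$ with $\eta=N^{-\kappa}$, and let $k$ be large in terms of $\kappa$. Let $\varphi$ be real with compact support, and let $\nu$ be a real measure of polynomially bounded variation. Stokes' formula gives
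\begin{equation}\label{HS}
\int\varphi\,d\nu=\frac1\pi\Im\int\tilde\varphi(z)\int\frac{\nu(dy)}{z-y}\,dx
\end{equation}
up to $O(N^{-10}\|\varphi\|_{C^{k+1}})$. With the same error, the extension respects products and analytic functions, and $\int\tilde\varphi\,dx=\int\varphi\,dx$.

An estimate \emph{on the line} means that for each $\varepsilon$ it holds with a loss $N^\varepsilon$ for all sufficiently small $\kappa$. Fixed powers of $1/\eta$ are then harmless. In particular, an estimate for a distribution gives the same estimate for its Cauchy transform on the line, and the converse follows from \eqref{HS}.

\emph{Stable quantities.} We write $\fd$ for a deterministic quantity that is $\prec1$ and does not depend on the tilt. We write $\fs$ for a quantity of the form $\fd+O_\prec(N^{-c_0})$, and call it \emph{stable}. By (R3), the Cauchy transforms of the two empirical measures are stable on the line. Products, analytic functions and contour integrals of stable quantities are stable.

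\emph{Mean square bounds.} We write $Y_t=O_2(\delta)$ if $N^{-1}\sum_t\E|Y_t|^2\le N^\varepsilon\delta^2$ for every $\varepsilon$ and large $N$. For a family indexed by particles, $|Y_t|^2$ means $N^{-1}\sum_i|Y_t(i)|^2$. For a distribution in $x$ we use the norm dual to $C^k$, with $k$ depending on $\varepsilon$. The sums are restricted to an arbitrary compact subset of the region under discussion.

\subsection{Exact identities}\label{S42}
Define
$$c_i=\prod_{k\ne i}\Big(1+\frac\theta{x_i-x_k}\Big),\qquad b_j=\prod_{k\notin I,\,k\ne j}\Big(1+\frac\theta{x_j-x_k}\Big)\quad(j\notin I).$$
For $i\in I$, with products over $k\in I\setminus i$, define
\begin{align*}
a_i&=\prod\Big(1+\frac\theta{x_i-x_k}\Big),& d_i&=a_i\prod\Big(1-\frac\theta{x_i+1-x_k}\Big),\\
a^*_i&=\prod\Big(1-\frac\theta{x_i-x_k}\Big),& d^*_i&=a^*_i\prod\Big(1+\frac\theta{x_i-1-x_k}\Big).
\end{align*}
We set $d_i=0$ if $a_i=0$, and $d^*_i=0$ if $a^*_i=0$. We indicate the time when it differs from $t$. All these numbers are non-negative. A particle is \emph{blocked} if $x_{i-1}-x_i=\theta$, which is equivalent to $c_i=0$.

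On compact subsets of $B$, each of these numbers either vanishes, or is $\prec1$ together with its inverse. Indeed, the particles within distance $N^\varepsilon$ contribute $O(\varepsilon\log N)$ to its logarithm. The others contribute $O(1)$, by (R1), (R2) and $n\le CN$.

For an unblocked particle define $\mathbf r_t(i)$ and $r_t(i)=\E_t\mathbf r_t(i)$ by
\begin{equation}\label{defr}
c_i\,\mathbf r_t(i)=\sum_{s\ge t}\one\{i\in I_t\cap\dots\cap I_s\}\,d_i(s)=\one_{i\in I}\big(d_i+c_i(t+1)\,\mathbf r_{t+1}(i)\big).
\end{equation}
For a blocked particle all three expressions vanish. Runs of jumps are short, so $\mathbf r$ and $r$ are $\prec1$.

Suppose that in $\mathbf x$ the particle $j$ rests at time $t$ and jumps at times $t+1,\dots,s$. Let $\mathbf x'$ be obtained by raising $x_j$ by one at times $t+1,\dots,s$. This is a path family exactly when $d_j(s)>0$. The map $(\mathbf x,s)\mapsto\mathbf x'$ is a bijection onto the families in which $j\in I_t$, $a_j^*>0$, and $j$ rests at some later time.

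In \eqref{W}, the factor at time $t$ is multiplied by $b_j/a_j^*(\mathbf x')$. The factor at a time $t'\in(t,s)$ is multiplied by $c_j(t'+1)/c_j(t')$, and the factor at time $s$ by $d_j(s)/c_j(s)$. Hence
\begin{equation}\label{move}
W(\mathbf x)\,\frac{b_j\,d_j(s)}{c_j(t+1)}=W(\mathbf x')\,a_j^*(\mathbf x'),\qquad\text{or equivalently}\qquad W(\mathbf x)\,d_j(s)=W(\mathbf x')\,d_j^*(\mathbf x').
\end{equation}
The move changes $X$, and so $\log\Gamma(X)$, by $O_\prec(N^{-2})$. Let $G$ be a function of $I$ and of the past. Summing the first identity over $s$ and using the Gibbs property gives
\begin{equation}\label{flip}
\E_t\big[\one_{j\notin I}\,b_j\,r_{t+1}(j)\,G(I\cup j)\big]=\E_t\big[\one_{j\in I}\,a_j^*\,G(I)\,(1+O_\prec(N^{-2}))\big].
\end{equation}

The weights are the residues of the functions
\begin{align*}
p(z)&=\prod_{i\in I}\Big(1+\frac\theta{Nz-x_i}\Big)=1+\sum_{i\in I}\frac{\theta a_i}{Nz-x_i},\qquad p^*(z)=\frac1{p(z-\theta/N)}=1-\sum_{i\in I}\frac{\theta a^*_i}{Nz-x_i},\\
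q(z)&=\prod_{j\notin I}\Big(1+\frac\theta{Nz-x_j}\Big)=1+\sum_{j\notin I}\frac{\theta b_j}{Nz-x_j},\qquad p(z)q(z)=1+\sum_i\frac{\theta c_i}{Nz-x_i}.
\end{align*}
In particular, each of the families $a,a^*,b,c$ sums to at most $n$. Adding a resting particle at $Nu$ changes $\sum b_j\varphi(\hat x_j)$ by
\begin{equation}\label{add}
\varphi(u)+\frac\theta N\sum_{j\notin I}b_j\frac{\varphi(\hat x_j)-\varphi(u)}{\hat x_j-u}=O(\|\varphi\|_{C^1}).
\end{equation}
The same holds for $a^*$, with $-\theta$ in place of $\theta$.

\subsection{Linearization}\label{S43}
A \emph{window} is an open rectangle together with smooth cutoffs $\psi(x)$ and $\chi(x)$. We require that $\psi=1$ near the closure of the horizontal side, and that $\chi=1$ near $\operatorname{supp}\psi$. We also require the product of $\operatorname{supp}\chi$ with the closed vertical side to lie in $B$. Windows cover $B$. Near $\operatorname{supp}\psi$ define
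$$R_t(x)=|f(x)|\exp\Big(-\theta\,\mathrm{p.v.}\!\int\frac{\chi(y)\rho(y)}{x-y}\,dy-\frac\theta N\sum_k\frac{1-\chi(\hat x_k)}{x-\hat x_k}\Big).$$
This is our prediction for $r_t$. It is bounded below and has bounded derivatives, and $R_{t+1}/R_t=1+\fs/N$. The function $R_{t+1}$ does not depend on the jumps of the particles in $\operatorname{supp}\psi$. Put $\xi_t(i)=r_t(i)/R_t(\hat x_i)-1$, and $\xi_t(i)=0$ if $i$ is blocked. We abbreviate $\xi_i=\xi_t(i)$, $\xi_j'=\xi_{t+1}(j)$ and $\psi_j=\psi(\hat x_j)$.

For $\delta\ge M/N$ consider the hypothesis
\begin{equation}\tag{$\mathrm H_\delta$}
\xi_t=O_2(\delta)\quad\text{and}\quad N^{-1}w(\cdot,t/N)=O_2(\delta)\quad\text{in every window.}
\end{equation}
It holds for $\delta=1$. The logarithm of the ratio of two functions $R_t$ from different windows is a smooth linear statistic of $w/N$. Under $(\mathrm H_\delta)$, the bound on $\xi$ therefore extends to all of $\operatorname{supp}\psi$.

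Let $\omega(z)=-\frac\theta N\int\frac{\chi(y)\partial_yw}{z-y}\,dy$. For a complex test function put $\ell_t(\varphi)=(\pi\theta)^{-1}\Im\int\varphi(x)\,\omega(x-\ii0)\,dx$. This is a linear statistic of $w/N$ with a smooth deterministic kernel. For real $\varphi$ it equals $-N^{-1}\int\varphi\,\partial_xw$. For real $\varphi$ supported in the window define
\begin{align*}
A_t(\varphi)&=\frac1N\sum_ic_ir_t(i)\varphi(\hat x_i),& S_t(\varphi)&=\frac1N\sum_ic_i\,(R_t\varphi)(\hat x_i)\,\xi_i,\\
J_t(\varphi)&=\frac1N\sum_{i\in I}\varphi(\hat x_i)-\int\varphi\rho_1,& T_t(\varphi)&=\frac1N\sum_{j\notin I}b_j\,\frac{R_{t+1}\varphi}{\Phi}(\hat x_j)\,\xi'_j .
\end{align*}
Here $\Phi=R_{t+1}q+p^*-g$, where
$$g(z)=\sum_j\frac{\theta\psi_j\big(\one_{j\notin I}\,b_jR_{t+1}(\hat x_j)-\one_{j\in I}\,a_j^*\big)}{Nz-x_j}.$$
The poles of $\Phi$ cancel in the window. It is a sum of divided differences, so its derivatives there are $O(1)$. By \eqref{add}, they change by $O(1/N)$ when a particle in $\operatorname{supp}\psi$ is removed or changes type.

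We show below that $\Phi\ge c$ outside an event of probability $O(N^{-K})$, for every $K$. Expressions that involve $1/\Phi$ are given arbitrary bounded values when $\Phi$ is not bounded below, or when $g/\tilde\Phi$ is not small.

\begin{lemma}\label{Lin}
Assume $(\mathrm H_\delta)$. Then
\begin{align}
A_t(\varphi)&=\frac1{\pi\theta}\int\varphi\Im f+\ell_t(\varphi f)+S_t(\varphi)+\frac\fd N+O_2(\delta N^{-c_0}),\label{linA}\\
\E_tJ_t(\varphi)&=\ell_t\Big(\frac{\varphi f}{1+f}\Big)+\E_tT_t(\varphi)+\frac\fd N+O_2(\delta N^{-c_0}).\label{linJ}
\end{align}
Uniformly in $x$,
\begin{equation}\label{resid}
\E_t\Big[\frac{R_{t+1}(x)\,\Phi(x+1/N)}{R_t(x)\,\Phi(x)}\Big]=1+O_2(\delta/N).
\end{equation}
Finally, the measures $N^{-1}\sum_ic_iR_t\,\delta_{\hat x_i}$ and $N^{-1}\sum_{j\notin I}b_j|1+f|^2\Phi^{-1}R_{t+1}\,\delta_{\hat x_j}$ both equal $(\pi\theta)^{-1}\Im f\,dx+O_\prec(N^{-c_0})$. The index $k$ in this last estimate depends only on $\varepsilon$ and $c_0$.
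\end{lemma}

\begin{proof}
We proceed in three steps.

\step1 Expanding the logarithms of the products gives, on the line and near $\operatorname{supp}\psi$,
\begin{equation}\label{basic}
\tilde R_t\,pq=\tilde fe^\omega+\frac\fs N,\qquad \tilde R_{t+1}q+p^*=\frac{1+\tilde fe^\omega+\fs/N}p .
\end{equation}
Here $\omega\prec N^{-c_0}$ and $\omega=O_2(\delta)$. The first identity and \eqref{HS} give \eqref{linA}, as well as the claim about the first measure.

Next, $\log p=\tilde P+\theta J_t(\chi/(z-\cdot))+O_\prec(1/N)$, where
$$P(x)=\theta\int\frac{\chi(y)\rho_1(y)}{x-\ii0-y}\,dy+\frac\theta N\sum_{k\in I}\frac{1-\chi(\hat x_k)}{x-\hat x_k}.$$
By (R2) we have $J_t\prec N^{-c_0}$. Since $\Im P=\pi\theta\rho_1$, the function $(1+f)e^{-P}$ is positive. By \eqref{basic}, its extension is within $O_\prec(N^{-c_0})$ of $\tilde R_{t+1}q+p^*$. So \eqref{HS} shows that the measure with Cauchy transform $g$ is $\prec N^{-c_0}$, and hence $g\prec N^{-c_0}$ on the line.

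In the window $\tilde\Phi+g=\tilde R_{t+1}q+p^*$. It follows that $\Phi\ge c$, and that $\tilde R_{t+1}q=\tilde\Phi\tilde f/(1+\tilde f)+O_\prec(N^{-c_0})$. This gives the claim about the second measure. The claims about the two measures use only (R1)--(R3), which explains the statement about $k$.

\step2 Put $G=g^{-1}\log(1+g/\tilde\Phi)=1/\tilde\Phi+O_\prec(N^{-c_0})$. Taking logarithms in \eqref{basic} gives
\begin{equation}\label{logs}
\log p+\log\tilde\Phi+gG=\log(1+\tilde f)+\frac{\tilde f\omega}{1+\tilde f}+\frac\fs N+O_2(\delta N^{-c_0}).
\end{equation}
Let $\Delta_jG=G(I\cup j)-G(I)$. By \eqref{flip},
\begin{equation}\label{gG}
\E_t[gG]=-\E_t\sum_{j\notin I}\frac{\theta\psi_jb_jR_{t+1}(\hat x_j)}{Nz-x_j}\Big(\xi_j'G+(1+\xi'_j)\Delta_jG\Big)+O_\prec(N^{-2}).
\end{equation}
Adding $j$ to $I$ multiplies both $q(z)$ and $p^*(z)$ by $1-\theta/(Nz-x_j)+O_\prec(N^{-2})$. By \eqref{HS} with $\eta^2$ in place of $\eta$, the value $g(z)$ is a contour integral of $q$ and $p^*$. Up to $O_\prec(1/N)$, the quantity $N\Delta_jG$ is therefore a combination of the kernels $1/(z'-\hat x_j)$, with $z'$ on these two lines and with stable coefficients. The measure $N^{-1}\sum\psi_jb_j\delta_{\hat x_j}$ is stable because $q$ is. So the terms with $\Delta_jG$ contribute $\fs/N+O_2(\delta/N)$ to \eqref{gG}.

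In the remaining term we replace $G$ by $1/\tilde\Phi$, at a cost $O_2(\delta N^{-c_0})$. Now apply $(\pi\theta)^{-1}\E_t\Im\int\tilde\varphi(\cdot)\,dx$ to \eqref{logs}. The term $\log\tilde\Phi$ contributes zero, since $\Phi$ is positive. The function $\log p$ is the Cauchy transform of Lebesgue measure on $\bigcup_{i\in I}[\hat x_i-\theta/N,\hat x_i]$. It contributes $\E_tN^{-1}\sum_{I}\varphi(\hat x_i)+\fs/N$. The term $gG$ contributes $-\E_tT_t(\varphi)$, up to the errors above. This proves \eqref{linJ}.

\step3 By Step 2 we have $\E_t[gG]=O_2(\delta)$, and $\E_tJ_t=O_2(\delta)$ on all compact subsets of $B$. Hence \eqref{logs} gives $\E_t[\log\Phi+P]=\log(1+f)+O_2(\delta)$ as a distribution. We take the real part and differentiate. Up to terms whose conditional mean is $O_2(\delta)$,
$$\partial_x\log\Phi=\partial_x\log|1+f|-\theta\,\mathrm{p.v.}\!\int\frac{\partial_y(\chi\rho_1)}{x-y}\,dy+\frac\theta N\sum_{k\in I}\frac{1-\chi(\hat x_k)}{(x-\hat x_k)^2}.$$
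From the definition of $R$ we have, up to $O(1/N)$,
$$N\log\frac{R_{t+1}}{R_t}=\partial_t\log|f|-\theta\,\mathrm{p.v.}\!\int\frac{\chi\,\partial_t\rho}{x-y}\,dy-\frac\theta N\sum_{k\in I}\Big(\frac{1-\chi(\hat x_k)}{(x-\hat x_k)^2}-\frac{\chi'(\hat x_k)}{x-\hat x_k}\Big).$$
By \eqref{Burgers} and $\partial_t\rho+\partial_x\rho_1=0$, the two right sides add up to $\theta J_t(\chi'/(x-\cdot))$. So the conditional mean of the sum of the left sides is $O_2(\delta)$ as a distribution. All its derivatives are bounded, so interpolation gives the same estimate in the supremum norm. This is \eqref{resid}.
\end{proof}

\subsection{The energy estimate}\label{S44}
Equations \eqref{linA} and \eqref{linJ} contain two different averages $S_t$ and $T_t$ of $\xi$. To compare them we introduce the matrix
$$\pi_{ij}=\frac{\theta a_ib_j}{(x_i-x_j)(x_i+1-x_j)}\quad(i\in I,\ j\notin I),\qquad \pi_{ii}=\begin{cases}c_i(t+1),&i\in I,\\ c_i,&i\notin I,\end{cases}$$
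with all other entries zero. The entries are non-negative because paths do not cross. For $i\in I$ we have $c_i=a_iq(\hat x_i)$ and $c_i(t+1)=a_iq(\hat x_i+1/N)$. For $j\notin I$ we have $c_j=b_jp(\hat x_j)$ and $c_j(t+1)=b_jp(\hat x_j-1/N)$. The partial fraction expansions of $q$ and $p$ now give
\begin{equation}\label{marg}
\sum_j\pi_{ij}=c_i,\qquad\sum_i\pi_{ij}=c_j(t+1).
\end{equation}
Thus $\pi_{ij}/c_i$ is a Markov kernel that carries the weights $c$ of one row to those of the next. The next lemma says that $\xi$ is almost a martingale along this walk.

\begin{lemma}\label{Eqn}
Assume $(\mathrm H_\delta)$. For the particles in the window,
$$c_i\xi_i=\E_t\sum_j\pi_{ij}\psi_j\xi'_j+e_i,\qquad e=O_2(\delta/N).$$
\end{lemma}

\begin{proof}
Fix an unblocked particle $i$. Put $u_0=\hat x_i$, $u_1=\hat x_i+1/N$ and $R=R_{t+1}$. In this proof $q,p^*,g$ and $\Phi$ are formed without particle $i$, so they do not depend on whether $i\in I$. They are regular at $u_0$ and $u_1$. Put $\gamma=\Phi(u_1)/\Phi(u_0)$. Then $\gamma=1+O_\prec(1/N)$ and $\Delta_j\gamma\prec N^{-2}$. Removing $i$ changes $\gamma$ by $O_\prec(N^{-2})$, so \eqref{resid} applies to it. All identities below hold up to $O_\prec(N^{-2})$.

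Since $d_i=a_ip^*(u_1)$, the recursion \eqref{defr} reads
\begin{equation}\label{e1}
c_iR_t(u_0)(1+\xi_i)=\E_t\big[\one_{i\in I}\,a_i\,(\Phi+g+Rq\,\xi'_i)(u_1)\big].
\end{equation}
Next apply \eqref{flip} with $j=i$ and $G=a_i\gamma$. We have $b_i(I)\,a_i(I\cup i)=c_i$ and $a_i^*=p^*(u_0)$. Add $\E_t[\one_{i\in I}c_iR(u_0)(1+\xi_i')\gamma]$ to both sides. This gives
\begin{equation}\label{e2}
c_i\,\E_t\big[\gamma R(u_0)(1+\xi'_i)\big]=\E_t\big[\one_{i\in I}\,a_i\,\gamma\,(\Phi+g+Rq\,\xi'_i)(u_0)\big].
\end{equation}
Now apply \eqref{flip} with $j\ne i$ and $G(I)=\one_{i\in I}\,a_i(I\setminus j)\,\gamma$. The product $a_j^*(I)\,a_i(I\setminus j)$ equals $a_j^*(I\setminus i)\,a_i(I)$. Summing over $j$ gives, for $u\in\{u_0,u_1\}$,
\begin{equation}\label{e3}
\E_t\big[\one_{i\in I}\,a_i\,\gamma\,g(u)\big]=-\E_t\Big[\one_{i\in I}\,a_i\,\gamma\sum_{j\notin I}\frac{\theta\psi_jb_jR(\hat x_j)\,\xi_j'}{Nu-x_j}\Big].
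\end{equation}
The same holds with $1$ in place of $\gamma$.

Subtract \eqref{e2} from \eqref{e1}. The terms with $\Phi$ cancel by the choice of $\gamma$. Insert \eqref{e3} and divide by $R_t(u_0)$. In the terms containing $\xi'$, replace $\gamma$ by $1$ and $R(\hat x_j)/R_t(u_0)$ by $1$. The latter ratio is $1+O((1+|x_i-x_j|)/N)$. We obtain the stated identity with
$$e_i=c_i\,\E_t\Big[\frac{\gamma R(u_0)}{R_t(u_0)}-1\Big]+O_\prec\Big(\frac1N\,\E_t\Big[|\xi'_i|+\sum_{j\ne i}\frac{\psi_j|\xi'_j|}{|x_i-x_j|}\Big]+\frac1{N^2}\Big).$$
This is $O_2(\delta/N)$ by \eqref{resid}, Schur's test and $\delta\ge1/N$.
\end{proof}

\begin{lemma}\label{Close}
Assume $(\mathrm H_\delta)$. Cut the row $t$ into blocks of macroscopic length $N^{-\alpha}$, where $0<\alpha<1/2$. There are random numbers $m=O_2(\delta)$, constant on each block, such that
\begin{equation}\label{poin}
\xi_i-m=O_2(\delta N^{-\alpha/2})\quad(c_i>0),\qquad \xi'_j-m=O_2(\delta N^{-\alpha/2})\quad(j\notin I,\ b_j>0).
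\end{equation}
Moreover, for some $c>0$ depending only on $c_0$,
\begin{equation}\label{closure}
S_t(\varphi)=\E_tT_t(|1+f|^2\varphi)+O_2(\delta N^{-c}).
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{Eqn} and \eqref{marg},
$$\E_t\sum_j\pi_{ij}(\psi_j\xi_j'-\xi_i)^2=\E_t\sum_j\pi_{ij}(\psi_j\xi'_j)^2-c_i\xi_i^2+2\xi_ie_i .$$
Let $\phi\ge0$ be a smooth cutoff supported in the window. By \eqref{marg} and the inverse-square decay of $\pi_{ij}$,
\begin{equation}\label{comm}
\sum_i\pi_{ij}\,\phi(\hat x_i,t)=c_j(t+1)\,\phi(\hat x_j(t+1),t+1)+O_\prec(1/N)\qquad(\psi_j\ne0).
\end{equation}
Multiply the first identity by $\phi(\hat x_i,t)$, sum over $i$ and $t$, and take expectations. The main terms telescope, and what remains is
\begin{equation}\label{energy}
\sum_t\E\sum_{i,j}\phi(\hat x_i,t)\,\pi_{ij}(\psi_j\xi'_j-\xi_i)^2\prec N\delta^2 .
\end{equation}

Put $L=N^{1-\alpha}$. In a block, let $\mathcal I$ be the set of unblocked jumping particles, and let $\mathcal J$ be the set of resting particles with $b_j>0$. In a packed cluster, the first particle of each type belongs to the corresponding set. By (R1) and (R2), we get $L/|\mathcal I|\prec1$ and $L/|\mathcal J|\prec1$. Also $1/\pi_{ij}\prec L^2$ on $\mathcal I\times\mathcal J$. Let $m$ be the mean of $\xi'$ over $\mathcal J$. Then
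$$\sum_{i\in\mathcal I}(\xi_i-m)^2+\sum_{j\in\mathcal J}(\xi'_j-m)^2\prec L\sum_{\mathcal I\times\mathcal J}\pi_{ij}(\xi'_j-\xi_i)^2 .$$
An unblocked resting particle lies in $\mathcal J$ and has $1/\pi_{ii}\prec1$. So the diagonal terms of \eqref{energy} control $\xi_i-\xi'_i$ for these particles. Summing over blocks and using \eqref{energy} proves \eqref{poin}.

Consider the two measures at the end of Lemma \ref{Lin}. Their atoms are $\prec1/N$ and are at least $\theta/N$ apart. By smoothing the indicator of a block, we see that they give each block the same mass up to $O_\prec(N^{-2\alpha})$, if $\alpha$ is small in terms of $c_0$. In $S_t(\varphi)$ and $T_t(|1+f|^2\varphi)$ we replace $\xi$ and $\xi'$ by $m$, and $\varphi$ by a constant on each block. This gives \eqref{closure}.
\end{proof}

\begin{lemma}\label{Boot}
The hypothesis $(\mathrm H_\delta)$ holds with $\delta=M/N$.
\end{lemma}

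\begin{proof}
Consider the set of $a\ge0$ for which $(\mathrm H_\delta)$ holds with $\delta=N^aM/N$. It is non-empty, and it is closed by the definition of $O_2$. Suppose that its minimum $a$ is positive. Take the corresponding $\delta$, and let $\varepsilon=a/10$. By \eqref{apriori} there is $k$ such that $\langle w,\phi\rangle$ has $L^2$ norm at most $N^\varepsilon M\|\phi\|_{C^k}$. Put $\tau=N^{-\varepsilon/(k+2)}$.

Let $Y_t$ be either $N^{-1}\int\varphi\,w(\cdot,t/N)$ or $S_t(\varphi)$. We claim that $Y_t-\E_tY_{t+1}=O_2(\delta/N)$. In the first case this follows from \eqref{linJ} and
\begin{equation}\label{Jw}
J_t(\varphi)=\int\varphi(x)\Big[w\Big(x,\frac{t+1}N\Big)-w\Big(x,\frac tN\Big)\Big]dx+\frac\fs N .
\end{equation}
In the second case it follows from Lemma \ref{Eqn} and \eqref{comm}.

Hence $Y_t=\E_t\bar Y_t+O_2(\tau\delta)$, where $\bar Y_t$ is a smooth average of $Y$ over the next $\tau N$ rows. In the first case $\bar Y_t=O_2(N^{2\varepsilon}M/N)$, by the choice of $\tau$. In the second case we express $S$ through $J$ and $\ell$, using \eqref{closure} and \eqref{linJ}. By \eqref{Jw} and summation by parts, the averages of $J$ and $\ell$ obey the same bound. In both cases we obtain, for some $c'>0$,
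$$Y_t=O_2\big(N^{2\varepsilon}M/N+\delta N^{-c'}\big)=O_2(\delta N^{-c''}).$$

It remains to improve the bound on $\xi$. Let $\varphi$ be a bump function on one block. Then \eqref{poin} bounds $m$ by $O_2(\delta N^{-\alpha/2}+\delta N^{-c''/2+C\alpha})$, where $C$ does not depend on $\alpha$. For small $\alpha$, both bounds in $(\mathrm H_\delta)$ have improved by a power of $N$. This contradicts the minimality of $a$.
\end{proof}

We now combine \eqref{linA}, \eqref{closure} and \eqref{linJ}, and use $|1+f|^2f/(1+f)=f+|f|^2$. The result is the closed relation
\begin{equation}\label{closed}
A_t(\varphi)=\frac1{\pi\theta}\int\varphi\Im f+\E_tJ_t(|1+f|^2\varphi)+\frac1N\int\varphi|f|^2\partial_xw+\frac\fd N+O_2(MN^{-1-c}).
\end{equation}

\subsection{Proof of Proposition \ref{Ward}}\label{S45}
By a partition of unity we may assume that $u$ is supported in a window. We normalize $\|u\|_{C^k}\le1$, and put $\varphi=\pi\theta u/\Im f$. From now on $\E$ refers to $\PP_N$, and $\Gamma=\Gamma(X)$. Subscripts $x$ and $t$ on $\varphi$, $w$ and $f$ denote derivatives.

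\step1 We derive the conservation law. Multiply \eqref{defr} by $\Gamma\varphi(\hat x_i,t/N)$, and sum over $i$ and $t$. Complete the sum of $c_i(t+1)\mathbf r_{t+1}(i)$ over $i\in I$ to a sum over all particles, with the test function evaluated at $\hat x_i(t+1)-1/N$. Transform the added terms by the second identity in \eqref{move}. With $\varphi^\flat(x,t)=N[\varphi(x,t)-\varphi(x-1/N,t-1/N)]$, this gives
\begin{equation}\label{cons}
\E\Big[\Gamma\sum_tA_t(\varphi^\flat)\Big]=\E\Big[\Gamma\sum_t\sum_{i\in I}\big(d_i\varphi(\hat x_i)-d^*_i\varphi(\hat x_i-1/N)\big)\Big]+\mathcal R,
\end{equation}
where
$$\mathcal R=\E\sum_{t,j,s}d_j(s)\,\varphi(\hat x_j-1/N,t/N)\,\big[\Gamma(X(\mathbf x'))-\Gamma(X(\mathbf x))\big].$$
The last sum is over the moves $\mathbf x\mapsto\mathbf x'$ of Section \ref{S42}.

\step2 We evaluate the right side of \eqref{cons}. A move increases $X$ by
$$N^{-2}\sum_{t<t'\le s}\varphi_0(\hat x_j(t'),t'/N)+O_\prec(N^{-3}).$$
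Each run of jumps has one starting time. Summing over $t$ and $s$ for fixed $(j,t')$ therefore reproduces \eqref{defr}, and
$$\mathcal R=\E\Big[\Gamma'(X)\,\frac1{N^2}\sum_{t,j}c_j\mathbf r_t(j)\,(\varphi\varphi_0)(\hat x_j,t/N)\Big]+O(N^{-1/2})\,\E\Gamma .$$
Write $\Gamma'=(\Gamma'+(C+1)\Gamma)-(C+1)\Gamma$. Sections \ref{S42}--\ref{S44} apply to both terms. The last claim of Lemma \ref{Lin} and Lemma \ref{Boot} give
$$\mathcal R=\langle u,\varphi_0\rangle\,\E\Gamma'+O(N^{-c})\,\E\Gamma .$$

Next we have the partial fraction expansion
$$\sum_{i\in I}\Big(\frac{d_i}{Nz-x_i}-\frac{d_i^*}{Nz-x_i+1}\Big)=\frac{\prod_{i\in I}S(Nz-x_i)-1}{\theta(1-\theta)} .$$
It is immediate for irrational $\theta$, and it extends to all $\theta$ by continuity. On the line, the right side equals $\sum_I(Nz-x_i)^{-1}(Nz-x_i+1)^{-1}+\fs/N^2$. By \eqref{HS}, the sum over $i$ in \eqref{cons} is $N^{-1}\sum_I\varphi_x(\hat x_i)+\fs/N$. By \eqref{Jw}, its sum over $t$ is $N\iint\varphi_x\rho_1+\langle w_t,\varphi_x\rangle+\fs$.

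\step3 We evaluate the left side of \eqref{cons} by \eqref{closed} and \eqref{Jw}. Up to $O(MN^{-c})\E\Gamma$, it is the expectation of $\Gamma$ times
$$\frac N{\pi\theta}\iint(\varphi_t+\varphi_x)\Im f+\big\langle|1+f|^2w_t+|f|^2w_x,\ \varphi_t+\varphi_x\big\rangle+\fd .$$
Equation \eqref{Burgers} gives
\begin{equation}\label{B2}
(1+f)(f_t+f_x)=f_x,\qquad f(f_t+f_x)=-f_t .
\end{equation}
The first identity implies $(\partial_t+\partial_x)\Im f=\pi\theta\,\partial_x\rho_1$. So the terms of order $N$ on the two sides of \eqref{cons} cancel.

The terms that are linear in $w$ combine to
\begin{equation}\label{bil}
\big\langle|1+f|^2w_t+|f|^2w_x,\varphi_t+\varphi_x\big\rangle-\langle w_t,\varphi_x\rangle=\iint\Re\big(D\varphi\,\overline{Dw}\big)+\Re f\,(\varphi_xw_t-\varphi_tw_x).
\end{equation}
Since $Df=0$ and $D-\bar D=2\ii\Im f\,(\partial_t+\partial_x)$, we have $D\Im f=-\Im f\cdot(\bar f_t+\bar f_x)$. Together with \eqref{B2}, this gives
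$$\cE(\varphi\Im f,w)=\iint\Re\big(D\varphi\,\overline{Dw}\big)-\varphi\,(\Re f_x\,w_t-\Re f_t\,w_x).$$
After an integration by parts this equals \eqref{bil}. Finally $\varphi\Im f=\pi\theta u$, and we collect the terms $\fd$ into $\mathfrak m(u)$. \qed

\section{Convergence to the GFF}\label{S5}
In this section we first use Proposition \ref{Ward} to lower $M$ to $1$, correcting the solution $h_N$ at each stage. We then identify the limit.

\subsection{Proof of Theorem \ref{ThmMain}}
It suffices to find, in every subsequence, a further subsequence along which the statement holds. Choose $B\Subset B_0\Subset\cD$ and condition as in Proposition \ref{PropReg}. We obtain a regular sequence on $B_0$. By (R1) it satisfies \eqref{apriori} with $M=N^{1-c_0}$. The rest of the proof has four steps.

\step1 We show that \eqref{apriori} implies $\sL w\prec1+MN^{-c}$. Let $\|u\|_{C^k}\le1$ and $X=\pi\theta\cE(u,w)-\mathfrak m(u)$, so that $\varphi_0=\pi\theta\sL u$. Apply Proposition \ref{Ward} with $\Gamma=1$ and with $\Gamma(x)=1+x_+^p$, where $p\ge3$. This gives
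$$\E X_+^{p+1}\le C\,\E X_+^{p-1}+CMN^{-c}\,(1+\E X_+^p).$$
The same holds for $-u$. Hence $\E|X|^{p+1}\le C(1+MN^{-c})^{p+1}$. Expanding test functions in a Fourier series and using $\mathfrak m\prec1$ gives the claim.

\step2 We correct $h_N$. Choose a smooth set $B_1$ with $B\Subset B_1\Subset B_0$. Let $\chi\in C_c^\infty(B_0)$ be equal to $1$ near $\overline{B_1}$. Let $\mathsf G$ be the Dirichlet inverse of $\sL$ on a smooth set that contains $\operatorname{supp}\chi$ and is compactly contained in $B_0$. Then
$$\chi w=\mathsf G(\chi\sL w)+v,\qquad v=\mathsf G([\sL,\chi]w).$$
The distribution $[\sL,\chi]w$ is supported away from $\overline{B_1}$. Hence $v$ is $\cF_{B_1}$-measurable. Near $\overline{B_1}$ it solves $\sL v=0$, and $\|v\|_{C^k}\prec M$ there for every $k$. By Step 1, $w-v\prec1+MN^{-c}$ on $B_1$.

The operator $\sL$ is a multiple of the linearized Euler--Lagrange operator. So $h_N+v/N$ solves the Euler--Lagrange equation up to $O_\prec(M^2/N^2)$, in every $C^k$. By the implicit function theorem, there is a solution $h_N'$ on $B_1$ with the same boundary values, such that $\|h'_N-h_N-v/N\|_{C^k}\prec M^2/N^2$. It is $\cF_{B_1}$-measurable, and
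$$H_N-Nh_N'\prec1+MN^{-c}+M^2/N\qquad\text{on }B_1.$$
Since $\|h_N'-h_N\|_{C^k}\prec N^{-c_0}$, the bounds (R1)--(R3) hold for $h'_N$ with the same $c_0$.

We now condition on $\cF_{B_1}$. This gives a regular sequence on $B_1$ in which $M$ is replaced by $\max(1,MN^{-\min(c,c_0)})$. After finitely many repetitions we reach a set $B_*\Supset B$ and a regular sequence on $B_*$ with $M=1$. Its solutions are $\cF_{B_*}$-measurable and converge to $h$. This proves the last assertion of the theorem.

\step3 For $M=1$ the error in Proposition \ref{Ward} tends to zero, and the variable $X$ of Step 1 has bounded moments. Every polynomial is a difference of two functions that define tilts. Hence
$$\E X^{p+1}=p\,\pi\theta\,\cE(u,u)\,\E X^{p-1}+o(1)\qquad(p\ge0).$$
So $\sqrt{\pi\theta}\,\cE(u,w)$, centered by its mean, converges in the sense of moments to a Gaussian of variance $\cE(u,u)$. The limit is computed with the form of $h$, and $u$ may be replaced by a sequence converging in $C_c^\infty$.

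This holds given $\cF_{B_*}$ for $u\in C_c^\infty(B_*)$. Regularity and the bound $w\prec1$ survive further conditioning, so it also holds given $\cF_B$ for $u\in C_c^\infty(B)$.

\step4 By linearity it suffices to treat one test function $\varphi\in C_c^\infty(B)$. Let $u_N=\sL_B^{-1}\varphi$, where $\sL$ is formed with $h_N$. This function is smooth up to $\partial B$. We extend the $u_N$ to a sequence that converges in $C_c^\infty(B_*)$. Since $\sL u_N-\varphi$ vanishes on $B$, the difference $\langle H_N,\varphi\rangle-\cE(u_N,w)$ is $\cF_B$-measurable.

Fix $\varepsilon>0$. The functions $u_N$ vanish on $\partial B$. So we can write $u_N=u'+u''+u'''_N$, with fixed $u'\in C_c^\infty(B)$ and $u''\in C_c^\infty(B_*\setminus\overline B)$, such that $\cE(u_N''',u_N''')\le\varepsilon$ for large $N$. We subtract from each of the three terms its conditional mean given $\cF_B$.

The term with $u''$ is $\cF_B$-measurable, so it disappears. By Step 3 on $B_*$, the term with $u'''_N$ has $L^p$ norm at most $C_p\sqrt\varepsilon$ in the limit. By Step 3 on $B$, the term with $u'$, multiplied by $\sqrt{\pi\theta}$, has conditional moments converging to those of a Gaussian of variance $\cE(u',u')$. As $\varepsilon\to0$, this variance tends to $\langle\varphi,\sL_B^{-1}\varphi\rangle$. \qed

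\subsection{Proof of Corollary \ref{Cor}}
For part (a), note that the proof above treats all test functions on a single event of full probability. By Step 1, the conditional moments of each order are bounded in terms of a $C^k$ norm of the test function. We can therefore choose a typical configuration outside $B$ for each $N$, by a diagonal argument over a countable dense set of test functions.

For part (b), write $X_N=Y_N+\E[X_N\mid\cF_B]$, where $B$ contains the support of $\varphi$. The two terms are orthogonal. By Theorem \ref{ThmMain}, $Y_N$ converges in law to a centered Gaussian of variance $V_B=\langle\varphi,\sL_B^{-1}\varphi\rangle$. Fatou's lemma gives $\liminf\E Y_N^2\ge V_B$, which proves the lower bound. If $\limsup\E X_N^2\le V$, then the second term has limiting mean square at most $V-V_B$. Letting $B$ increase to $\cD$ completes the proof. \qed

\end{document}
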